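\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\REV}{\mathit{REV}}
\newcommand{\head}[1]{\vskip 8pt\noindent\textbf{#1}\ }
\newcommand{\pf}[1]{\vskip 8pt\noindent\emph{Proof of #1.}\ }

\begin{document}

\title{\Large On Revenue Monotonicity for All Subadditive Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When several items are for sale, raising the buyers' values can lower the optimal revenue. How large can the loss be? Consider $m$ items, $n$ buyers, and two distributions $\cF$ and $\cG$ of valuations over independent items, where $\cG$ stochastically dominates $\cF$. Yao (2017) proved that a deterministic dominant-strategy mechanism for $\cG$ can earn $1/1448$ of the optimal Bayesian revenue for $\cF$ if the valuations are fractionally subadditive (XOS), and an $\Omega(1/\log m)$ fraction if they are subadditive. We prove that it can earn $1/20$ for all subadditive valuations. The fraction improves to $1/12$ for XOS valuations, and to $1/8$ for one subadditive buyer. Moreover, one mechanism serves for all such $\cG$ at once; alternatively, the items may be arbitrarily correlated under $\cF$. Taking $\cG=\cF$ gives a constant-factor approximation to optimal revenue in dominant strategies for subadditive buyers. The best previous factor for that problem was $O(\log\log m)$, due to D\"utting, Kesselheim and Lucier (2020). A constant was known for Bayes--Nash implementation, by work of Cai, Chen and Wu (2023).
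\end{abstract}

\section{Introduction}

A seller who learns that every buyer has come to value every bundle more highly would hardly expect to earn less. For a single item this expectation is correct, by Myerson's theory \cite{Myerson}. For two items it is already wrong, as Hart and Reny \cite{HR} showed with one additive buyer. The question is therefore quantitative. If $\cG$ stochastically dominates $\cF$, is the revenue obtainable under $\cG$ at least $1/\lambda$ times that obtainable under $\cF$, for an absolute constant $\lambda$?

For one buyer and independent items, positive answers have come from the analysis of simple mechanisms. Babaioff et al.\ \cite{BILW} give $\lambda=6$ for additive valuations, and recent work of Huang \cite{Huang} lowers this to $2.645$. For subadditive valuations Rubinstein and Weinberg \cite{RW} give $\lambda=338$, and Cai and Zhao \cite{CZ} reduced the underlying approximation ratio to $40$.

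The case of many buyers was first treated by Yao \cite{Yao}, building on \cite{CZ}. His comparison is a demanding one. The mechanism for $\cG$ must be deterministic and dominant-strategy incentive compatible (DIC), while the mechanism for $\cF$ may be randomized and merely Bayesian incentive compatible (BIC). He obtained $\lambda=1448$ for XOS valuations and $\lambda=O(\log m)$ for subadditive ones. There have since been two advances on the subadditive case. D\"utting, Kesselheim and Lucier \cite{DKL} found a deterministic DIC mechanism within a factor $O(\log\log m)$ of the optimal revenue. Cai, Chen and Wu \cite{CCW} reached a constant factor, $231$, at Bayes--Nash equilibria of simultaneous auctions, and they derived approximate monotonicity of the BIC revenue from their analysis. To our knowledge no constant was known in dominant strategies, even for $\cG=\cF$.

Our main result is that Yao's comparison holds with $\lambda=20$ for all subadditive valuations and all $m,n$. It rests on two auxiliary theorems. The first concerns posted prices that sell at most one item to each buyer. The second is a prophet inequality whose payoff is the revenue from bundle prices and entry fees.

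\vskip 8pt
\noindent\textbf{Contributions of this work:} \ 1) We remove the dependence on $m$ from the theorem of \cite{Yao}, and we lower its XOS constant from $1448$ to $12$. The same result closes, up to a constant, the gap between DIC and BIC revenue for subadditive buyers. 2) We weaken the hypotheses. Full item independence is needed only for some distribution lying between $\cF$ and $\cG$, and the mechanism depends on that distribution alone. 3) We avoid the step responsible for the earlier losses. The mechanisms of \cite{CZ,DKL} use additive item prices, which keep a buyer's surplus subadditive and hence concentrated. It is open whether such prices can give a constant fraction even of the welfare. We show that entry fees extract surplus under \emph{arbitrary} monotone bundle prices, provided the analysis counts those prices twice (Lemma 1). This lets us use the prices of a dynamic program, together with the covering method that Correa and Cristi \cite{CC} developed for welfare.

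We do not determine the best value of $\lambda$; our results place it between $1.27$ and $20$. We also make no claim of computational efficiency, since the bundle prices may have exponential description.

\section{Main Results}

A \emph{valuation} is a function $v:2^{[m]}\to[0,\infty)$ with $v(\emptyset)=0$. We write $v(j)$ for $v(\{j\})$. A \emph{market} $\cF=F_1\times\cdots\times F_n$ gives each buyer $i$ a distribution $F_i$ over valuations. Buyers are always independent, with quasilinear utilities. We write $\cF\preceq\cG$ if for each $i$ one can couple $v\sim F_i$ and $g\sim G_i$ so that $v(S)\le g(S)$ for all $S$. This is the relation $\preceq_v$ of \cite{Yao}. We identify types with the valuations they induce, since a randomized mechanism can resample any other information in a type.

A market is \emph{subadditive} if its valuations are monotone and satisfy $v(S\cup T)\le v(S)+v(T)$ for all $S,T$. It is \emph{XOS} if each valuation is a maximum of nonnegative additive functions. It has \emph{independent items} if buyer $i$'s valuation is determined by independent variables $t_{i1},\dots,t_{im}$, with the value of $S$ depending only on $(t_{ij}\mid j\in S)$. It has \emph{independent singletons} if, for each buyer, the $m$ values $v(j)$ are independent. The latter condition is weaker. The setting of \cite{Yao} is that of subadditive markets with independent items.

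Let $\REV_{BIC}(\cF)$ be the supremum of expected revenue over randomized, BIC, interim individually rational mechanisms with nonnegative payments. Let $\REV_{DIC}(\cF)$ be the supremum over deterministic, DIC, ex post individually rational mechanisms. A \emph{sequential mechanism} visits buyers $1,\dots,n$ in order. Buyer $i$ is shown a menu of priced bundles, determined by $i$ and the set $R$ of unsold items. She takes a utility-maximizing bundle if its utility is nonnegative, and otherwise takes nothing and pays nothing. Remaining ties are broken by a fixed rule. Such a mechanism is deterministic, DIC and ex post individually rational. We write $M(\cG)$ for the expected revenue of $M$ in market $\cG$.

In Theorems 1--3, $\cH$ is a subadditive market with independent items, and $u_i\sim H_i$. We assume that
\begin{equation}\label{finite}
\sup_{a>0}\ a\Pr\{u_i([m])\ge a\}<\infty\qquad\text{for every } i.
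\end{equation}
If this fails, a single price for the grand bundle earns arbitrarily much in every $\cG\succeq\cH$. For $c\ge 0$ let
\[
r_{ij}(c)=\sup_{a>0}\ a\Pr\{u_i(j)\ge c+a\}.
\]
This is the best profit from selling item $j$ alone to buyer $i$ when the item costs the seller $c$.

\head{Theorem 1}[Unit-Demand Pricing] There are numbers $\tau_i,\beta_j\ge0$, with $Q_1=\sum_i\tau_i$, such that:\\
(A) For each $\varepsilon>0$, some sequential mechanism selling at most one item to each buyer earns at least $Q_1-\varepsilon$ in every market $\cG\succeq\cH$ with independent singletons.\\
(B) $\sum_j r_{ij}(\beta_j+\tau_i)\le\tau_i$ for every $i$, and $\sum_j\beta_j\le Q_1$. If $n=1$, all $\beta_j$ are $0$.

\vskip 8pt
Put $K=1$ if $n=1$, put $K=5/3$ if $n>1$ and $\cH$ is XOS, and put $K=4$ otherwise.

\head{Theorem 2}[Bundle Prices with Entry Fees] There is a finite number $Q_2\ge0$ such that:\\
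(A) For each $\varepsilon>0$, some sequential mechanism earns at least $Q_2-\varepsilon$ in every market $\cG\succeq\cH$.\\
(B) Let $T_i\subseteq[m]$ be random sets, where $T_i$ may be correlated with $u_i$, and suppose that $\sum_i\Pr\{j\in T_i\}\le1$ for every $j$. Then for all $\theta_1,\dots,\theta_n\ge0$,
\[
\sum_i E\,u_i(T_i)\ \le\ 3KQ_2+\frac{3K}{16}\sum_i\theta_i+\sum_iE\sum_{j\in T_i}(u_i(j)-\theta_i)^+ .
\]

The next theorem is our main result.

\head{Theorem 3}[Subadditive Combinatorial Auction] There is a sequential mechanism $M$, depending only on $\cH$, such that
\[
M(\cG)\ \ge\ \frac1{20}\,\REV_{BIC}(\cF)
\]
for every subadditive market $\cF\preceq\cH$ and every market $\cG\succeq\cH$ with independent singletons. The constant $20$ can be replaced by $12$ if $\cH$ is XOS, and by $8$ if $n=1$.

\vskip 8pt
The choice $\cH=\cF$ gives one mechanism for all dominating markets with independent singletons. The choice $\cH=\cG$ gives the following improvement of Theorem 3 of \cite{Yao}, in which the items may be correlated under $\cF$.

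\head{Corollary} If $\cF\preceq\cG$ are subadditive markets and $\cG$ has independent items, then
\[
\REV_{DIC}(\cG)\ \ge\ \frac1{20}\,\REV_{BIC}(\cF).
\]
The constant can be replaced by $12$ if $\cG$ is XOS, and by $8$ if $n=1$.

\vskip 8pt
Finally, we record some limits on further improvement. One buyer suffices for all of them.

\head{Theorem 4}[Limits]\\
(A) There are XOS markets $\cF\preceq\cG$, both with independent items, such that $\REV_{DIC}(\cF)>1.27\,\REV_{BIC}(\cG)$.\\
(B) No constant works in Theorem 3 if we drop the subadditive inequality for $\cF$, or the monotonicity of the valuations in $\cF$, or the independence of singletons in $\cG$.

\vskip 8pt
Theorem 1 is proved in Section 3, Theorems 2 and 3 in Section 4, and Theorem 4 in Section 5.

\section{Unit-Demand Pricing}

The prices in this section add a threshold for the buyer to a threshold for the item. This follows the bipartite matching prophet inequality of Gravin and Wang \cite{GW}. The use of thresholds for pricing to unit-demand buyers goes back to Chawla et al.\ \cite{CHMS}.

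\pf{Theorem 1} Each $r_{ij}$ is finite by Eq.~\ref{finite}. It is nonincreasing and $1$-Lipschitz, being the supremum over $\xi$ of the functions $c\mapsto(\xi-c)^+\Pr\{u_i(j)\ge\xi\}$. Put $b_{n+1,j}=0$. For $i=n,\dots,1$, use the intermediate value theorem to choose $\tau_i\ge0$ with
\[
\tau_i=\sum_j\rho_{ij},\qquad\text{where }\rho_{ij}=r_{ij}(b_{i+1,j}+\tau_i),
\]
and put $b_{ij}=b_{i+1,j}+\rho_{ij}$. Then $\sum_jb_{1j}=Q_1$. Let $\beta_j=b_{2j}$. Since $b_{i+1,j}\le\beta_j\le b_{1j}$ for all $i\ge 1$, part (B) follows.

For (A), choose $a_{ij}>0$ such that the price $\xi_{ij}=b_{i+1,j}+\tau_i+a_{ij}$ satisfies
\[
a_{ij}\Pr\{u_i(j)\ge\xi_{ij}\}\ge\rho_{ij}-\frac{\varepsilon}{nm}.
\]
Offer buyer $i$ any one unsold item $j$ at price $\xi_{ij}$.

Run this mechanism in $\cG$, and condition on the set $R$ available to buyer $i$. For $g\sim G_i$, the events $A_j=\{g(j)\ge\xi_{ij}\}$ are independent, and each is at least as likely as under $H_i$. The buyer purchases exactly when some $A_j$ with $j\in R$ occurs. Let $\pi$ be the probability of this. Define the \emph{margin} to be $\xi_{ij}-b_{i+1,j}$ if she buys $j$, and $0$ if she buys nothing. Every sale has margin at least $\tau_i$. If $A_j$ is the only one of these events to occur, the margin is $\tau_i+a_{ij}$, and this has probability at least $(1-\pi)\Pr\{A_j\}$. Since $\tau_i\ge\sum_{j\in R}\rho_{ij}$, the expected margin is at least
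\[
\pi\tau_i+(1-\pi)\sum_{j\in R}a_{ij}\Pr\{A_j\}\ \ge\ \sum_{j\in R}\rho_{ij}-\frac\varepsilon n .
\]
Just before buyer $i$ arrives, let the \emph{potential} be the revenue collected so far plus $\sum_{j\in R}b_{ij}$. Her visit changes it by the margin minus $\sum_{j\in R}\rho_{ij}$, so it falls by at most $\varepsilon/n$ in expectation. The potential starts at $Q_1$ and ends at the total revenue. \qed

\section{Subadditive Combinatorial Auctions}

\subsection{Background}

An optimal online allocation policy can be implemented by charging each buyer the loss in continuation value that her purchase causes \cite[Section 7]{CC}. We apply this principle to continuation \emph{revenue}, and add an entry fee as in \cite{CZ}.

\head{Definition} \emph{Continuation Prices}\\
Put $W_{n+1}=0$. For $i=n,\dots,1$, sets $S\subseteq R\subseteq[m]$ and a valuation $u$, let
\begin{align*}
C_i(R,S)&=W_{i+1}(R)-W_{i+1}(R\setminus S),\\
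U_i(u,R)&=\max_{S\subseteq R}\,\bigl(u(S)-C_i(R,S)\bigr),\\
\Delta_i(R)&=\sup_{\eta>0}\ \eta\Pr\{U_i(u_i,R)\ge\eta\},\\
W_i(R)&=W_{i+1}(R)+\Delta_i(R).
\end{align*}
Let $Q_2=W_1([m])$.

\head{Fact 1} Each $W_i$ is finite, nonnegative and monotone. Hence $C_i(R,S)$ is nonnegative and monotone in $S$.

\vskip 8pt
\noindent\emph{Proof.} Assume this for $W_{i+1}$. Then $0\le U_i(u_i,R)\le u_i([m])$, so $\Delta_i(R)$ is finite by Eq.~\ref{finite}. Let $R\subseteq R'$ and $d=W_{i+1}(R')-W_{i+1}(R)\ge0$. The quantity
\[
U_i(u,R)+W_{i+1}(R)=\max_{S\subseteq R}\bigl(u(S)+W_{i+1}(R\setminus S)\bigr)
\]
is monotone in $R$, so $U_i(u,R')\ge U_i(u,R)-d$. For every $\eta>0$ we get
\[
\eta\Pr\{U_i(u_i,R)\ge\eta\}\le d+(\eta-d)^+\Pr\{U_i(u_i,R')\ge\eta-d\}\le d+\Delta_i(R').
\]
Thus $\Delta_i(R)\le d+\Delta_i(R')$, which says that $W_i(R)\le W_i(R')$. \qed

\head{Definition} \emph{Entry Fee Mechanism}\\
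For each $i$ and $R$, choose $\eta>0$ with $\eta\Pr\{U_i(u_i,R)\ge\eta\}\ge\Delta_i(R)-\varepsilon/n$. When $R$ is the set of unsold items, offer buyer $i$ each $S\subseteq R$ at the price $\eta+C_i(R,S)$.

\vskip 8pt
When $n=1$ we have $C_1=0$, and this amounts to pricing the grand bundle.

\subsection{Proof of Theorem 2}

For part (A), let the potential just before buyer $i$ be the revenue so far plus $W_i(R)$. A buyer with valuation $g$ purchases exactly when $U_i(g,R)\ge\eta$. Whichever bundle she picks, the potential changes by
\[
\eta\,\one[U_i(g,R)\ge\eta]-\Delta_i(R).
\]
Now $U_i(g,R)\ge U_i(u,R)$ whenever $g\ge u$. So in any $\cG\succeq\cH$ the expected change is at least $-\varepsilon/n$. The potential starts at $Q_2$ and ends at the total revenue, which proves (A).

Part (B) will follow from two lemmas. The first concerns a single buyer facing fixed bundle prices.

\head{Lemma 1}[Surplus under Bundle Prices] Fix $i$, $R$ and $\theta\ge0$. There is a random variable $\Gamma\ge0$, determined by $u_i$, such that $E\,\Gamma\le3\Delta_i(R)+\frac3{16}\theta$ and, simultaneously for all $T\subseteq R$,
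\[
u_i(T)\ \le\ \Gamma+2C_i(R,T)+\sum_{j\in T}(u_i(j)-\theta)^+ .
\]

\head{Lemma 2}[Covering] Let $T_1,\dots,T_n$ be as in Theorem 2. For each $i$ there is a random pair $B_i\subseteq R_i\subseteq[m]$, independent of $(u_i,T_i)$, such that:\\
(a) $\Pr\{j\in B_i\}=1/K$ for all $i,j$;\\
(b) $u(T)\le K\cdot E\,u(T\cap B_i)$ for each fixed valuation $u$ of $H_i$ and each fixed set $T$;\\
(c) $\sum_iE\bigl[\Delta_i(R_i)+\frac23C_i(R_i,T_i\cap B_i)\bigr]\le Q_2$.

\vskip 8pt
Assume the lemmas. Apply (b), then Lemma 1 conditionally on $R_i$, and then (a). This gives
\begin{align*}
E\,u_i(T_i)&\le K\cdot E\,u_i(T_i\cap B_i)\\
&\le K\cdot E\bigl[3\Delta_i(R_i)+2C_i(R_i,T_i\cap B_i)\bigr]+\frac{3K}{16}\theta_i+E\sum_{j\in T_i}(u_i(j)-\theta_i)^+ .
\end{align*}
Summing over $i$ and using (c) proves part (B). It remains to prove the two lemmas.

The surplus of a buyer facing bundle prices need not be subadditive. We therefore split her \emph{value}, and charge each part the price of the whole bundle. A valuable bundle with no valuable item then yields two disjoint bundles with high surplus, which is unlikely. We bound that probability by a stopping-time argument in the manner of Hoffmann-J{\o}rgensen \cite{HJ}. The function of $p$ in Eq.~\ref{two} below also appears in \cite{JLTX,Huang}.

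\pf{Lemma 1} Write $u=u_i$, $C(S)=C_i(R,S)$ and $\Delta=\Delta_i(R)$. For $I\subseteq R$, let $U(I)=\max_{S\subseteq I}(u(S)-C(S))$. This is nonnegative, is monotone in $I$, and depends only on $(t_{ij}\mid j\in I)$. Define
\[
Y=\max_{0\le k\le m}\min\{U(R\cap[k]),\,U(R\setminus[k])\},\qquad
\Gamma=\min\{U(R),\,2Y+\theta\}.
\]

Let $T\subseteq R$ and $h=Y+C(T)$. Since $C$ is monotone, for each $k$ at least one of $u(T\cap[k])$ and $u(T\setminus[k])$ is at most $h$. If $u(T)>h$, take the least $k$ with $u(T\cap[k])>h$. Then $k\in T$, $u(T\cap[k-1])\le h$ and $u(T\setminus[k])\le h$. Subadditivity gives $u(T)\le2h+u(k)$. So in all cases
\[
u(T)\le 2Y+\theta+2C(T)+\sum_{j\in T}(u(j)-\theta)^+ .
\]
We also have $u(T)\le U(R)+C(T)$. The two bounds together give the stated inequality for $u(T)$.

We now bound $E\,\Gamma$. If $\Delta=0$, then $U(R)=0$ almost surely and we are done. Otherwise fix $a>2\Delta$ and let $p=\Pr\{U(R)>a\}$, so that $p\le\Delta/a<1/2$. Put
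\[
\alpha_k=\Pr\{U(R\cap[k])>a\},\qquad \alpha'_k=\Pr\{U(R\setminus[k])>a\}.
\]
Then $0=\alpha_0\le\dots\le\alpha_m=p$. The events defining $\alpha_k$ and $\alpha'_k$ are independent, and each implies $U(R)>a$. Hence $1-p\le(1-\alpha_k)(1-\alpha'_k)$.

If $Y>a$, then $U(R\setminus[k])>a$ holds at the least $k$ with $U(R\cap[k])>a$. Whether a given $k$ is this least index depends only on $t_{i1},\dots,t_{ik}$. Therefore
\begin{equation}\label{two}
\begin{aligned}
\Pr\{Y>a\}&\le\sum_{k=1}^m(\alpha_k-\alpha_{k-1})\Bigl(1-\frac{1-p}{1-\alpha_k}\Bigr)
\le\int_0^p\Bigl(1-\frac{1-p}{1-\alpha}\Bigr)d\alpha\\
&=p+(1-p)\ln(1-p)=\sum_{\ell\ge2}\frac{p^\ell}{\ell(\ell-1)} ,
\end{aligned}
\end{equation}
where the second inequality holds because the integrand is decreasing. Using $p\le\Delta/a$ and integrating over $a>2\Delta$, we obtain
\[
E(Y-2\Delta)^+\le\Delta\sum_{\ell\ge2}\frac{2^{1-\ell}}{\ell(\ell-1)^2}
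\le\Delta\Bigl(\frac14+\frac1{48}+\frac1{36}\cdot\frac14\Bigr)=\frac5{18}\Delta .
\]

Let $s=4\Delta+\theta$, so that $\Gamma\le\min\{U(R),s\}+2(Y-2\Delta)^+$. We have $\Pr\{U(R)>a\}\le\min\{1,\Delta/a\}$ for all $a>0$, and $1+\ln y\le\ln\frac{16}3+\frac3{16}y$ for all $y>0$. Thus
\[
E\min\{U(R),s\}\le\Delta\Bigl(1+\ln\frac s\Delta\Bigr)\le\Delta\ln\frac{16}3+\frac3{16}s .
\]
It follows that $E\,\Gamma\le(\ln\frac{16}3+\frac34+\frac59)\Delta+\frac3{16}\theta$. The coefficient of $\Delta$ is less than $2.98$. \qed

\vskip 8pt
The sets in Lemma 2 come from an auxiliary process that is used only in the analysis. For XOS valuations it is the thinning procedure of Alaei \cite{Alaei}. For subadditive valuations it is a variant of the random scores of Correa and Cristi \cite{CC}, in the recursive form of MacRury et al.\ \cite{MNP}. A cover by four sets was obtained by Kroll et al.\ \cite{KMRS}, who allow the expected demand for each item to approach $1$. We need demand only $2/3$, and this permits a short direct proof.

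\pf{Lemma 2} Let $T'_1,\dots,T'_n$ be independent, where $T'_i$ is a copy of $T_i$ with probability $2/3$ and is empty otherwise. Put $x_{ij}=\Pr\{j\in T'_i\}$, so that $\sum_ix_{ij}\le2/3$. Suppose that random sets $B_i\subseteq R_i$ satisfy
\begin{equation}\label{process}
R_1=[m],\qquad R_{i+1}\subseteq R_i\setminus(T'_i\cap B_i),\qquad (R_i,B_i)\text{ is independent of }T'_i .
\end{equation}
Take $T_i$ independent of these sets. By Fact 1,
\begin{align*}
E\,W_{i+1}(R_{i+1})&\le E\bigl[W_{i+1}(R_i)-C_i(R_i,T'_i\cap B_i)\bigr]\\
&=E\bigl[W_i(R_i)-\Delta_i(R_i)-\tfrac23C_i(R_i,T_i\cap B_i)\bigr].
\end{align*}
Summing over $i$ gives (c). So Eq.~\ref{process} implies (c). There are now three cases.

\vskip 4pt
\emph{One buyer.} Take $R_1=B_1=[m]$ and $R_2=\emptyset$.

\vskip 4pt
\emph{XOS valuations.} Start with $R_1=[m]$. Form $B_i$ by keeping each $j\in R_i$ with probability $\frac35/\Pr\{j\in R_i\}$, using fresh coins, and let $R_{i+1}=R_i\setminus(T'_i\cap B_i)$. This is well defined, because inductively
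\[
\Pr\{j\in R_i\}=1-\tfrac35\sum_{k<i}x_{kj}\ge\tfrac35 .
\]
Eq.~\ref{process} and (a) hold by construction. For (b), apply (a) to an additive function that lies below $u$ and agrees with it on $T$.

\vskip 4pt
\emph{Subadditive valuations.} We use vectors in $\mathbb N^m$, where $\mathbb N=\{0,1,\dots\}$, and write $\vee$ for the coordinatewise maximum. Given a distribution $\nu$ on $\mathbb N^m$, define random vectors by $L_1=0$ and
\[
L_{i+1}=L_i\vee A_i,\qquad
A_i(j)=\begin{cases}1+\Lambda_i(j)&\text{if }j\in T'_i,\\ 0&\text{otherwise.}\end{cases}
\]
Here $\Lambda_i$ is a fresh random vector, distributed as the maximum of a copy of $L_i$ and an independent sample from $\nu$. Thus $\Lambda_1,\dots,\Lambda_n,T'_1,\dots,T'_n$ are mutually independent. Let $\Phi(\nu)$ be the distribution of $L_{n+1}$.

We claim that $\Phi$ has a fixed point. Let $\mathcal P$ be the set of distributions on $\mathbb N^m$ under which every coordinate has mean at most $19$. It is a convex, closed and tight set of probability vectors, and so it is compact in $\ell^1(\mathbb N^m)$. For $\nu\in\mathcal P$,
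\[
E\,L_{i+1}(j)\le E\,L_i(j)+x_{ij}\bigl(20+E\,L_i(j)\bigr).
\]
Hence $20+E\,L_{n+1}(j)\le20\prod_i(1+x_{ij})\le20e^{2/3}<39$, and $\Phi$ maps $\mathcal P$ into itself. The vector $L_{n+1}$ can be generated from fewer than $2^n$ independent samples of $\nu$, together with randomness that does not depend on $\nu$. So $\Phi$ is Lipschitz in $\ell^1$. Schauder's theorem gives $\nu\in\mathcal P$ with $\Phi(\nu)=\nu$.

Use this $\nu$, draw $\Theta\sim\nu$ independently of everything above, and set
\[
\hat R_i=\{j\mid L_i(j)\le\Theta(j)\},\qquad
\hat B_i=\{j\mid L_i(j)\le\Theta(j)\le\Lambda_i(j)\}.
\]
If $j\in T'_i\cap\hat B_i$, then $L_{i+1}(j)>\Theta(j)$. So these sets satisfy Eq.~\ref{process}, and hence (c).

Fix $i$, and let $\Omega=A_i\vee\dots\vee A_n$. Then $\Omega$ is independent of $L_i$, and $L_i\vee\Omega=L_{n+1}$ has distribution $\nu$. Take copies $X_1,\dots,X_4$ of $L_i$ and copies $\Omega_1,\Omega_2$ of $\Omega$, all independent. Put $P_1=X_1\vee X_2\vee\Omega_1$ and $P_2=X_3\vee X_4\vee\Omega_2$. Each of the four triples
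\begin{gather*}
(X_1,\ X_2\vee\Omega_1,\ P_2),\qquad (X_2,\ X_1\vee\Omega_1,\ P_2),\\
(X_3,\ X_4\vee\Omega_2,\ P_1),\qquad (X_4,\ X_3\vee\Omega_2,\ P_1)
\end{gather*}
has the distribution of $(L_i,\Theta,\Lambda_i)$. At each coordinate $j$, at least one of the triples is in nondecreasing order. Indeed, by symmetry we may assume $P_1(j)\le P_2(j)$ and $X_1(j)\le X_2(j)$, and then the first triple is in order.

We thus have four coupled copies $(R^\ell,\hat B^\ell)$ of $(\hat R_i,\hat B_i)$ with $\bigcup_\ell\hat B^\ell=[m]$. Put $B^\ell=\hat B^\ell\setminus\bigcup_{k<\ell}\hat B^k$, so that the sets $B^\ell$ partition $[m]$. Let $(R_i,B_i)=(R^\ell,B^\ell)$ for an independent uniform $\ell\in\{1,2,3,4\}$. Property (a) is immediate, and (b) follows from subadditivity. Property (c) is inherited from $(\hat R_i,\hat B_i)$, because $C_i$ is monotone in its second argument. \qed

\subsection{Proof of Theorem 3}

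Fix a subadditive market $\cF\preceq\cH$ and a BIC, interim individually rational mechanism for $\cF$. Suppose buyer $i$ reports $v$ and the others report truthfully. Let $S_i(v)$ be her random bundle and $p_i(v)$ her expected payment. Fix $\gamma\in(0,1)$.

As in \cite{CDW,CZ}, we separate a buyer's favorite item from the rest of her bundle. The next lemma bounds her payment by the value of the rest, plus a term involving the one item. It is a version of the familiar discounting argument for approximately truthful mechanisms (see \cite{RW}), averaged over a range of discounts. It uses no independence between items.

\head{Lemma 3}[Payments] Fix $i$, $j$ and $c\ge0$. There is a nondecreasing function $D:\mathbb R\to[0,\infty)$ with $E\,D(u_i(j)-c)\le r_{ij}(c)\ln(1/\gamma)$ such that, for every valuation $v$ of $F_i$,
\[
(1-\gamma)\bigl(p_i(v)-c\Pr\{j\in S_i(v)\}\bigr)\ \le\ E\,v(S_i(v)\setminus\{j\})+D(v(j)-c).
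\]

\pf{Lemma 3} Write $x(v)=\Pr\{j\in S_i(v)\}$ and $q(v)=p_i(v)-c\,x(v)$. Let $\phi(z)$ be the supremum of $0$ and of the numbers $z\,x(v')-q(v')$, over all reports $v'$ with $q(v')\ge0$. The function $\phi$ is convex, nondecreasing and $1$-Lipschitz, and it vanishes for $z\le0$. Hence $\phi(z)=\int(z-y)^+d\mu(y)$ for a measure $\mu$ on $[0,\infty)$ of mass at most $1$. Define
\[
D(z)=\gamma\,\phi(z/\gamma)-\phi(z)=\int\!\!\int_{\gamma y}^{y}\one[z>a]\,da\,d\mu(y).
\]
This function is nonnegative and nondecreasing. The bound on its expectation follows from $\Pr\{u_i(j)-c>a\}\le r_{ij}(c)/a$.

The stated inequality is trivial if $q(v)<0$, so assume $q(v)\ge0$. Put $z=v(j)-c$ and $w=E\,v(S_i(v)\setminus\{j\})$. By subadditivity, reporting $v$ gives the buyer utility at most $z\,x(v)-q(v)+w$. By monotonicity, reporting $v'$ gives her at least $z\,x(v')-q(v')$. Incentive compatibility and individual rationality therefore imply
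\[
\phi(z)\le z\,x(v)-q(v)+w .
\]
The definition of $\phi$ gives $\gamma\,\phi(z/\gamma)\ge z\,x(v)-\gamma\,q(v)$. Subtracting, we get $D(z)\ge(1-\gamma)q(v)-w$. \qed

\vskip 8pt
Take $\tau_i,\beta_j$ from Theorem 1, and let $D_{ij}$ be the function given by Lemma 3 for $c=\beta_j+\tau_i$. Couple $v_i\sim F_i$ with $u_i\sim H_i$ so that $v_i\le u_i$. Given this pair, draw $S_i$ from the distribution of $S_i(v_i)$. Feasibility of the mechanism gives
\begin{equation}\label{exante}
\sum_i\Pr\{j\in S_i\}\le1\qquad\text{for every }j.
\end{equation}
Put $Z_{ij}=u_i(j)-\beta_j-\tau_i$. Let $J_i$ be the least $j$ maximizing $Z_{ij}$, and let $T_i=S_i\setminus\{J_i\}$.

Conditionally on $(v_i,u_i)$, apply Lemma 3 to the item $J_i$. We have $v_i(T_i)\le u_i(T_i)$, and the term involving $D$ is at most $\sum_jD_{ij}(Z_{ij})$. By Theorem 1(B), this sum has expectation at most $\tau_i\ln(1/\gamma)$. Hence
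\begin{equation}\label{pay}
(1-\gamma)\,E\,p_i(v_i)\le(1-\gamma)\tau_i+E\bigl[\beta_{J_i}\one[J_i\in S_i]\bigr]+E\,u_i(T_i)+\tau_i\ln\frac1\gamma .
\end{equation}

By Eq.~\ref{exante}, Theorem 2(B) applies to the sets $T_i$. Take $\theta_i=2\tau_i$, and note that $(u_i(j)-2\tau_i)^+\le\beta_j+(Z_{ij}-\tau_i)^+$. We obtain
\begin{equation}\label{core}
\sum_iE\,u_i(T_i)\le3KQ_2+\frac{3K}8Q_1+\sum_iE\sum_{j\in T_i}\beta_j+\sum_iE\sum_{j\ne J_i}(Z_{ij}-\tau_i)^+ .
\end{equation}

To bound the last term, fix $i$, and let $N_a$ be the number of items $j$ with $Z_{ij}>a$. Theorem 1(B) gives $E\,N_a\le\tau_i/a$ for $a>0$. The variables $Z_{i1},\dots,Z_{im}$ are independent, so
\[
E(N_a-1)^+\le E\binom{N_a}2\le\frac{(E\,N_a)^2}2\le\frac{\tau_i^2}{2a^2}.
\]
Since $J_i$ maximizes $Z_{ij}$, exactly $(N_a-1)^+$ items other than $J_i$ have $Z_{ij}>a$. Consequently
\begin{equation}\label{tail}
E\sum_{j\ne J_i}(Z_{ij}-\tau_i)^+=\int_{\tau_i}^\infty E(N_a-1)^+\,da\le\frac{\tau_i}2 .
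\end{equation}
(If $\tau_i=0$, the integrand is zero.)

Now sum Eq.~\ref{pay} over $i$, and insert Eq.~\ref{core} and Eq.~\ref{tail}. The terms involving $\beta$ add up to $\sum_iE\sum_{j\in S_i}\beta_j$, which is at most $\sum_j\beta_j$ by Eq.~\ref{exante}. As the mechanism was arbitrary,
\[
\REV_{BIC}(\cF)\le Q_1+\frac1{1-\gamma}\left(3KQ_2+\sum_j\beta_j+\Bigl(\frac{3K}8+\frac12+\ln\frac1\gamma\Bigr)Q_1\right).
\]
Let $Q=\max\{Q_1,Q_2\}$. Recall that $\sum_j\beta_j\le Q$, and that $\sum_j\beta_j=0$ if $n=1$. The resulting bounds on $\REV_{BIC}(\cF)$ are
\begin{align*}
K=4,\ \gamma=\tfrac1{19}:&\qquad \bigl(1+\tfrac{19}{18}(15+\ln19)\bigr)Q\le19.95\,Q,\\
K=\tfrac53,\ \gamma=\tfrac1{10}:&\qquad \bigl(1+\tfrac{10}{9}(\tfrac{57}8+\ln10)\bigr)Q\le11.5\,Q,\\
K=1,\ \gamma=\tfrac17:&\qquad \bigl(1+\tfrac{7}{6}(\tfrac{31}8+\ln7)\bigr)Q\le7.8\,Q.
\end{align*}
If $Q=0$ there is nothing to prove. Otherwise put $\varepsilon=Q/1000$. Let $M$ be the mechanism of Theorem 1 if $Q=Q_1$, and that of Theorem 2 if not. It depends only on $\cH$, and it earns at least $0.999\,Q$ in every $\cG\succeq\cH$ with independent singletons. This proves Theorem 3. \qed

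\section{Limits of Monotonicity}

We use one standard fact \cite{Myerson}. If one buyer has value $z$ for one item, no incentive compatible, individually rational mechanism earns more than $\sup_a a\Pr\{z\ge a\}$. In the menus below, ties are broken in the seller's favor.

\pf{Theorem 4} (A) Take a variable on $[\frac14,1]$ that is at least $a$ with probability $1/(4a)$ for each $a$ in that interval. Round it down to a fine grid $\frac14=z_1<\dots<z_N=1$, and call the result $z_\kappa$. Every posted price earns at most $1/4$ from $z_\kappa$. As the grid is refined, $E\,z_\kappa$ tends to $(1+\ln4)/4$.

The items are $0,1,\dots,N$, and the index $\kappa$ is part of the type of item $0$. For nonempty $S$, define the valuations in $\cF$ and $\cG$ by
\[
v(S)=1+z_\kappa\one[\{0,\kappa\}\subseteq S],\qquad g(S)=1+z_\kappa\one[0\in S].
\]
Each is the maximum of the unit-demand function $\one[S\ne\emptyset]$ and one additive function, so both are XOS. Both markets have independent items, and $v\le g$.

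In $\cF$, offering each pair $\{0,k\}$ at price $1+z_k$ earns $1+E\,z_\kappa$. Given a mechanism for $\cG$, subtract from each payment the probability of receiving a nonempty bundle. What remains is an incentive compatible, individually rational mechanism for one item of value $z_\kappa$. Hence $\REV_{BIC}(\cG)\le5/4$. For a fine enough grid, the ratio of the two revenues exceeds $1.27$, because $(5+\ln4)/5>1.277$.

(B) Let $\kappa=k$ with probability $2^{-k}$ for $k\in[N]$. With the remaining probability, let all values be zero. On the items $0,\dots,N$, let $\cH=\cG$ have the valuation $2^\kappa\one[0\in S]$, so that $\REV_{BIC}(\cG)\le2$. For $\cF$, take either
\[
v(S)=2^\kappa\one[\{0,\kappa\}\subseteq S]\qquad\text{or}\qquad v(S)=2^\kappa\one[\{0\}\subseteq S\subseteq\{0,\kappa\}].
\]
The first valuation is monotone, and the second satisfies the subadditive inequality. In both cases $\cF\preceq\cH$, and offering each $\{0,k\}$ at price $2^k$ earns $N$.

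For the last assertion, let $V_1,\dots,V_N$ be independent, with $V_k=2^k$ with probability $2^{-k}$ and $V_k=0$ otherwise. Let $\cF=\cH$ have the valuation $\max_{k\in S}V_k$. Offering each item $k$ at price $2^k$ earns
\[
E\max_kV_k=\sum_{k}\prod_{\ell>k}(1-2^{-\ell})\ge N/2 .
\]
Let $\cG$ give every nonempty bundle the value $\max_{k\in[N]}V_k$. Then $\cG\succeq\cH$. This maximum is at least $2^k$ with probability at most $2^{1-k}$, so $\REV_{BIC}(\cG)\le2$. \qed

\end{document}
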